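\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\C {\mathbb{C}}
\def\P {\mathbb{P}}
\def\A {\mathfrak{A}}
\def\Cr {\mathrm{Cr}}
\def\Br {\mathrm{Br}}
\def\eps {\varepsilon}

\title{Finite subgroups of Cremona groups with stable moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct continuous families of pairwise not stably conjugate finite subgroups of Cremona groups.
In rank three, such families exist for every group of even order that acts faithfully on a rational surface.
\end{abstract}

\sloppy
\maketitle

\section{Introduction}
\label{section:intro}

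An embedding of a finite group $G$ into the Cremona group $\Cr_n(\C)$ is a faithful action of $G$ on the field $\C(x_1,\ldots,x_n)$.
Adding variables with trivial action, one obtains inclusions
$$
\Cr_n(\C)\subset\Cr_{n+1}(\C)\subset\Cr_{n+2}(\C)\subset\ldots
$$
Two subgroups of $\Cr_n(\C)$ are called \emph{stably conjugate} if they become conjugate in one of these groups (see \cite{Popov} and \cite{BP}).
This relation is coarser than conjugacy, and birational rigidity does not control it.
The cohomological invariant of \cite{BP} does obstruct stable conjugacy, but it takes only countably many values.

In \cite[Question~1.2]{Krylov}, Krylov asked which groups have continuous families of pairwise non-conjugate embeddings into $\Cr_n(\C)$.
The most studied case is that of simple non-abelian groups.
Those contained in $\Cr_2(\C)$ are $\A_5$, $\mathrm{PSL}_2(\mathbb{F}_7)$ and $\A_6$, and they form finitely many conjugacy classes (see \cite{DI}).
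By \cite[Theorems~1.3 and~1.5]{Prokhorov}, exactly three more groups appear in $\Cr_3(\C)$, namely
$\mathrm{SL}_2(\mathbb{F}_8)$, $\A_7$ and $\mathrm{PSp}_4(\mathbb{F}_3)$, and each of these three has finitely many conjugacy classes there.

Three conjugacy classes of $\mathrm{PSL}_2(\mathbb{F}_7)$ in $\Cr_3(\C)$ were found in \cite{CS12}, and five classes of $\A_6$ in \cite{CS14}.
For $\A_5$, Krylov \cite[Theorem~1.3]{Krylov} constructed families of non-conjugate embeddings of arbitrarily large dimension.
He conjectured that the embeddings of $\mathrm{PSL}_2(\mathbb{F}_7)$ and $\A_6$ form only discrete families up to conjugation \cite[Conjecture~1.4]{Krylov}.

We answer Krylov's question in its stronger, stable form.
For every non-trivial subgroup $G$ of the symmetric group $\mathfrak{S}_n$, we show that $\Cr_n(\C)$ contains continuum many
stable conjugacy classes of subgroups isomorphic to $G$ (Theorem~\ref{theorem:permutation}).
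Our main result is that rank three suffices for every finite subgroup of $\Cr_2(\C)$ of even order.
In this case the stable conjugacy classes, and even the stable isomorphism classes of the fields of invariants,
depend on arbitrarily many parameters (Theorem~\ref{theorem:main}).
In particular, Krylov's conjecture fails for both groups, and no number of additional variables repairs it.

The proof uses several known ideas.
Corestrictions of cyclic algebras are a standard source of classes in relative Brauer groups (cf.\ \cite{FKS}).
Our unramified classes are of the kind found by Artin and Mumford \cite{AM}, and we treat them as in \cite{CTO}.
Degenerations were introduced into the study of stable rationality by Voisin \cite{Voisin},
and were used to prove variation of stable birational types by Shinder \cite{Shinder} and Schreieder \cite{Schreieder}.
The dimension is kept low by de Jong's theorem \cite{deJong}.

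\section{Permutation groups}
\label{section:permutation}

All fields have characteristic zero. We refer to \cite{CTS} and \cite{GS} for the basic properties of Brauer groups.
For a prime $p$, we write $(a,b)$ for the class of the symbol algebra of degree $p$.
It vanishes if and only if $b$ is a norm from the extension generated by $\sqrt[p]{a}$.

Let $L$ be the function field of a smooth projective variety $Y$ over a field $\Bbbk$.
A class in $\Br(L)$ is \emph{unramified over $\Bbbk$} if it has zero residue at every discrete valuation of $L$ trivial on $\Bbbk$.
Such classes form the group $\Br(Y)$, and they stay unramified in finitely generated extensions of $L$.

We will test Brauer classes on fields of the form
\begin{equation}
\label{equation:Omega}
\Omega=\Lambda((u))((\eps)),\qquad \Bbbk\subset\Lambda,\qquad \Br(\Lambda)=0.
\end{equation}

\begin{remark}
\label{remark:embedding}
Let $F\subset\Omega$ be a subfield finitely generated over $\Bbbk$, and let $X$ be an integral $F$-variety with a smooth $\Omega$-point.
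Then the inclusion $F\subset\Omega$ extends to an embedding $F(X)\hookrightarrow\Omega$.
Indeed, $\Omega$ is complete and has infinite transcendence degree over $F$.
By the implicit function theorem, we can move the point until its \'etale coordinates are algebraically independent over $F$.
\end{remark}

\begin{lemma}
\label{lemma:test}
Let $L$ be finitely generated over $\Bbbk$, and let $\beta\in\Br(L)$.
Suppose that the image of $\beta$ in $\Br(L(t_1,\ldots,t_r))$ is the pull-back of a class in $\Br(Y)$
by a $\Bbbk$-morphism to a projective $\Bbbk$-variety $Y$.
Then every $\Bbbk$-embedding of $L$ into a field~\eqref{equation:Omega} kills $\beta$.
\end{lemma}

\begin{proof}
Extend the embedding to $L(t_1,\ldots,t_r)$ by Remark~\ref{remark:embedding}.
Then $\beta_\Omega$ is the value of a class $\gamma\in\Br(Y)$ at an $\Omega$-point of $Y$.
Since $Y$ is projective, this point extends to $\Lambda((u))[[\eps]]$.
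The Brauer group of a complete local ring equals that of its residue field,
so that $\beta_\Omega$ comes from the value of $\gamma$ at a $\Lambda((u))$-point.
For the same reason, the latter comes from $\Br(\Lambda)=0$.
\end{proof}

\begin{remark}
\label{remark:constants}
Let $k$ be algebraically closed, let $k_1$ be finitely generated over $k$, and let $c\in k_1\setminus k$.
Then there are an algebraically closed field $\kappa\supset k$ and a $k$-embedding
$$
k_1\hookrightarrow\kappa((\eps))
$$
that sends $c$ into $\eps\kappa[[\eps]]$.
To obtain it, complete $k_1$ along a component of the zero divisor of $c$ on a normal projective model,
and pass to the algebraic closure of the residue field.
\end{remark}

Let us begin with a construction that works for every finite group.

\begin{theorem}
\label{theorem:permutation}
Let $G$ be a non-trivial subgroup of $\mathfrak{S}_n$.
Then $\Cr_n(\C)$ contains continuum many subgroups isomorphic to $G$, no two of which are stably conjugate.
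\end{theorem}

\begin{proof}
We may assume that $\{1,\ldots,l\}$ is a $G$-orbit with $l>1$.
By \cite[Theorem~1]{FKS}, whose proof uses the classification of finite simple groups,
a finite group acting transitively on more than one point contains an element of prime power order without fixed points.
Let $\sigma\in G$ be such an element for this orbit, and let its order $q$ be a power of the prime $p$.

For $c\in\C\setminus\{0,1\}$, put
$$
f_c=\frac{(t-c)(t-1)}{t}.
$$
Let $X_c$ be the variety with coordinates $y_1,\ldots,y_n,t$ given by
$$
y_1\cdots y_l=f_c.
$$
It is rational of dimension $n$, and $G$ acts faithfully on it by permuting the $y_i$.
This gives a subgroup $G_c\subset\Cr_n(\C)$, defined up to conjugation.

Let $\sigma$ multiply a new variable $w$ by a primitive root of unity of degree $q$. Put $s=w^q$ and
$$
L_c=\C(X_c)(w)^{\langle\sigma\rangle}.
$$
Then $L_c$ is the function field of a twisted form of $X_c$ over $\C(s)$.
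The length of each cycle of $\sigma$ on $\{1,\ldots,l\}$ is divisible by $p$.
Multiplying together every $p$-th variable in each of these cycles, we obtain a $\sigma^p$-invariant function $z$ such that
$$
z\cdot\sigma(z)\cdots\sigma^{p-1}(z)=f_c.
$$
Thus $f_c$ is a norm from $L_c(\sqrt[p]{s})$, so that in $\Br(L_c)$ we have
$$
\beta:=(s,t-c)=-\Big(s,\frac{t-1}{t}\Big).
$$
At each discrete valuation trivial on $\C(s)$, one of the functions $t-c$ and $(t-1)/t$ is a unit.
Hence $\beta$ is unramified over $\C(s)$.

Suppose that $G_c$ and $G_{c'}$ are stably conjugate, and let $k\subset\C$ be the algebraic closure of $\mathbb{Q}(c')$.
We claim that $c\in k$. Since $k$ is countable, this implies the theorem.

Twist $X_{c'}$ in the same way by the element that corresponds to $\sigma$ under the conjugation.
We see that, for some $r$, the field $L_c(t_1,\ldots,t_r)$ is isomorphic over $\C(s)$ to the function field of $Y_{\C(s)}$,
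where $Y$ is a smooth projective geometrically rational variety over $k(s)$.
The fields $k(s)$ and $\C(s)$ have cohomological dimension one.
So, by the Hochschild--Serre spectral sequence, $\Br(Y)$ and $\Br(Y_{\C(s)})$ are the first cohomology groups of their absolute Galois groups
with coefficients in the geometric Picard lattice of $Y$.
Both Galois groups act on this lattice through the same finite group. Therefore, $\Br(Y)=\Br(Y_{\C(s)})$, and $\beta$ comes from $\Br(Y)$.

The above isomorphism of fields and this equality of Brauer classes are defined over a subfield $k_1\subset\C$
that is finitely generated over $k$ and contains $c$.
Denote by $L_1$ the field obtained in the same way as $L_c$, with $k_1$ in place of $\C$.

Assume that $c\notin k$. Remark~\ref{remark:constants} gives an embedding
$$
k_1(s,t)\hookrightarrow\Omega=\kappa(s)((t))((\eps)),\qquad c\in\eps\kappa[[\eps]].
$$
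Modulo $\eps$ one has $f_c\equiv t-1$, so that $f_c$ has an $l$-th root in $\Omega$ by Hensel's lemma.
The point
$$
y_1=\ldots=y_l=\sqrt[l]{f_c},\qquad y_{l+1}=\ldots=y_n=0
$$
is fixed by $\sigma$. Thus it gives a smooth $\Omega$-point on the twisted form, viewed as a variety over $k_1(s,t)$.
By Remark~\ref{remark:embedding}, our embedding extends to $L_1$.
Since $\Br(\kappa(s))=0$ by Tsen's theorem, Lemma~\ref{lemma:test} with $\Bbbk=k(s)$ gives $\beta_\Omega=0$.
On the other hand, $\beta_\Omega=(s,t)$.
This class is non-zero over $\kappa(s)((t))$, since its residue is non-zero, and it stays non-zero over $\Omega$.
This is a contradiction.
\end{proof}

For $\A_6$, this construction requires rank six. To reach rank three, we will use fibrations over surfaces.

\section{Severi--Brauer fibrations over quotient surfaces}
\label{section:surfaces}

Let $G\subset\Cr_2(\C)$ be a finite subgroup, and let $\sigma\in G$ be an element of prime order $p$.
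Regularize the action of $G$ on a smooth projective rational surface $S$. Put
$$
T=S/\langle\sigma\rangle,\qquad U=S/G,
$$
and let $\pi\colon T\to U$ be the natural finite morphism.
Denote by $K\supset E\supset F$ the function fields of $S$, $T$ and $U$, respectively.
Write $K=E(\sqrt[p]{a})$, where $a\in E$.

\begin{lemma}
\label{lemma:split}
For every $b\in E^*$, the class $\mathrm{cores}_{E/F}(a,b)\in\Br(F)$ is split by $K$.
\end{lemma}

\begin{proof}
Since $K/F$ is Galois, the restriction of this class to $K$ is a sum of $G$-conjugates of the restriction of $(a,b)$ to $K$.
The latter is zero.
\end{proof}

Choose an ample curve $\Sigma\subset U$ outside of which $S\to U$ is \'etale.
Denote by $\widetilde{\Sigma}$ its reduced preimage on $T$.
Fix a very ample line bundle $\mathcal{L}$ on $T$ such that $\mathcal{L}\cdot\widetilde{\Sigma}>|G|$, and such that the space
$$
W=H^0\big(T,\mathcal{L}^{p}\otimes\mathcal{I}_{\widetilde{\Sigma}}\big)
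$$
defines an embedding of $T\setminus\widetilde{\Sigma}$.
For a section $g$ of $\mathcal{L}$, put
$$
Z(g)=\pi\big(\{g=0\}\cap\widetilde{\Sigma}\big)\subset\Sigma.
$$

Fix a positive integer $m$, and choose general sections $g_1,\ldots,g_m,h_1,\ldots,h_m$ of $\mathcal{L}$.
Since $\mathcal{L}$ is very ample, they have the following properties.
\begin{itemize}
\item[(A)] The restrictions of $g_i$ and $h_i$ to $\widetilde{\Sigma}$ are linearly independent,
and $Z(g_i)$ is a finite set with at least two points.
\item[(B)] The $2m$ sets $Z(g_i)$ and $Z(g_i+h_i)$ are pairwise disjoint.
\item[(C)] For $j\ne i$, the function $g_j/h_j$ is regular and injective on the finite set $\pi^{-1}(Z(g_i))$.
\end{itemize}
Let $\mathcal{U}\subset\C^m$ consist of all $c=(c_1,\ldots,c_m)$ such that the $2m$ sets $Z(g_i)$ and $Z(g_i+c_ih_i)$ are pairwise disjoint.
It is Zariski open, and it is not empty by~(B).

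Finally, choose a general section $\rho\in W$.
For a section $g$ of $\mathcal{L}$ that does not vanish identically on $\widetilde{\Sigma}$, put
$$
b(g)=1+\frac{\rho}{g^p}\in E^*,\qquad \beta(g)=\mathrm{cores}_{E/F}\big(a,b(g)\big)\in\Br(F).
$$
Denote by $D(g)$ the divisor $g^p+\rho=0$ on $T$, and by $\Delta(g)$ its image on $U$. Then
\begin{equation}
\label{equation:trace}
\Delta(g)\cap\Sigma=Z(g).
\end{equation}

For a scheme point $y\in U$, denote by $F_y$ the field of fractions of the henselization of $\mathcal{O}_{U,y}$.
Define $E_x$ for $x\in T$ in the same way.
Then $E\otimes_F F_y=\prod_{\pi(x)=y}E_x$, so that
\begin{equation}
\label{equation:sum}
\beta(g)_{F_y}=\sum_{\pi(x)=y}\mathrm{cores}_{E_x/F_y}\big(a,b(g)\big)_{E_x}.
\end{equation}

\begin{lemma}
\label{lemma:local}
Let $x\in T$ be a closed point or the generic point of a curve.
Suppose that either $x\notin D(g)$, or $x$ is a closed point outside $\widetilde{\Sigma}$.
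Then $(a,b(g))$ is split by $E_x$.
\end{lemma}

\begin{proof}
Suppose that $x\in\widetilde{\Sigma}$. Then $x\notin D(g)$ and $\rho(x)=0$, so that $g(x)\ne 0$.
Thus $b(g)$ takes the value $1$ at $x$, and it is a $p$-th power in $E_x$.

Now suppose that $x\notin\widetilde{\Sigma}$, so that $S\to T$ is \'etale over $x$.
If $x$ is closed, then $a$ is a $p$-th power in $E_x$.
Otherwise, the orders of $a$ and $b(g)=(g^p+\rho)/g^p$ at $x$ are both divisible by $p$.
Hence our class comes from the Brauer group of the henselization of $\mathcal{O}_{T,x}$.
This is the Brauer group of the function field of a curve, which is trivial by Tsen's theorem.
\end{proof}

\begin{lemma}
\label{lemma:ramified}
The curve $\Delta(g_i)$ is irreducible, and $\beta(g_i)$ has non-zero residue along it.
\end{lemma}

\begin{proof}
The divisor $D=D(g_i)$ is a general member of the linear system spanned by $g_i^p$ and $W$.
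This system embeds $T\setminus\widetilde{\Sigma}$.
Let $S^\circ\subset S$ be the preimage of this open set. The group $G$ acts freely on $S^\circ$.
By Bertini's theorems, the preimage $C\subset S^\circ$ of $D$ is smooth and irreducible.
By (A), no component of $D$ lies in $\widetilde{\Sigma}$. Thus $D$ is reduced and irreducible.

Let $\gamma\in G\setminus\langle\sigma\rangle$.
For $z\in S^\circ$, the points $z$ and $\gamma(z)$ have different images in $T$,
so that a general member of our system passing through the former image misses the latter.
Hence $\gamma(C)\ne C$. We see that the stabilizer of $C$ in $G$ is exactly $\langle\sigma\rangle$.

Let $x$ and $y$ be the generic points of $D$ and $\Delta(g_i)$.
It follows that $E_x=F_y$, and that $E_x(\sqrt[p]{a})$ is an unramified field extension of $E_x$ of degree $p$.
The function $b(g_i)$ has a simple zero along $D$: indeed, $g_i$ does not vanish on $D$, because $D\in|\mathcal{L}^p|$.
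Therefore, the summand of \eqref{equation:sum} that corresponds to $x$ has non-zero residue.
The other points over $y$ do not lie on $D$, and their summands vanish by Lemma~\ref{lemma:local}.
\end{proof}

For $c\in\mathcal{U}$, put
\begin{equation}
\label{equation:alpha}
\alpha_c=\sum_{j=1}^{m}\Big(\beta(g_j)-\beta(g_j+c_jh_j)\Big)\in\Br(F).
\end{equation}
Every curve on $U$ meets $\Sigma$. So, by \eqref{equation:trace}, any two of the $2m$ curves $\Delta(g_j)$ and $\Delta(g_j+c_jh_j)$
meet only in closed points outside $\Sigma$.
In particular, Lemmas~\ref{lemma:local} and~\ref{lemma:ramified} show that $\alpha_c$ has order $p$.

By de Jong's theorem \cite{deJong}, the index of a Brauer class over the function field of a surface
over an algebraically closed field of characteristic zero equals its order.
Thus $\alpha_c$ is the class of a Severi--Brauer variety $P_c$ of dimension $p-1$ over $F$.
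By Lemma~\ref{lemma:split}, it becomes a projective space over $K$. Hence
$$
K(P_c)\cong\C(x_1,\ldots,x_{p+1}).
$$
The group $G$ acts faithfully on this field, and its field of invariants is
$$
L_c=F(P_c).
$$
Denote by $G_c\subset\Cr_{p+1}(\C)$ the resulting subgroup.
For $p=2$, it acts on a rational threefold fibered into conics over $S$.

\begin{proposition}
\label{proposition:unramified}
For every $c\in\mathcal{U}$, the image of $\beta(g_i)$ in $\Br(L_c)$ is unramified over~$\C$.
\end{proposition}

\begin{proof}
Let $v$ be a discrete valuation of $L_c$ trivial on $\C$, and let $y$ be its center on $U$.
If $y$ is the generic point, then $F$ lies in the valuation ring, and the residue is zero.
Otherwise, $F_y$ embeds over $F$ into the completion $\widehat{L}$ of $L_c$ at $v$.

By Lemma~\ref{lemma:local} and \eqref{equation:sum}, at most one of the $2m$ classes that appear in \eqref{equation:alpha} is non-zero over $F_y$.
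Indeed, if two of them were non-zero, then $y$ would lie on both corresponding curves.
So it would be a closed point outside $\Sigma$, where all these classes vanish.
Since $\alpha_c$ is split by $L_c$, we conclude that each of the $2m$ classes is split by $\widehat{L}$.
\end{proof}

\begin{remark}
\label{remark:Artin-Mumford}
By Lemmas~\ref{lemma:local} and~\ref{lemma:ramified}, the classes $\beta(g_1),\ldots,\beta(g_m)$ are linearly independent over $\mathbb{F}_p$.
By Amitsur's theorem, the kernel of $\Br(F)\to\Br(L_c)$ is generated by $\alpha_c$.
Hence the unramified Brauer group of $L_c$ contains $(\mathbb{Z}/p\mathbb{Z})^{m-1}$.
In particular, the field of invariants of $G_c$ is not stably rational for $m\geqslant 2$.
\end{remark}

\section{Stable conjugacy}
\label{section:stable}

We keep the objects constructed in Section~\ref{section:surfaces}.
The surface $S$ with its $G$-action, and $a$, $\Sigma$, $\mathcal{L}$, $g_i$, $h_i$, $\rho$, are defined over
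a countable algebraically closed subfield $k_0\subset\C$.
For a field $k\supset k_0$, we write $F_k$ and $E_k$ for the function fields of $U$ and $T$ over $k$.
Lemmas~\ref{lemma:local} and~\ref{lemma:ramified} remain valid over every algebraically closed extension of $k_0$.

\begin{theorem}
\label{theorem:main}
Let $c,c'\in\mathcal{U}$. Suppose that the fields $L_c$ and $L_{c'}$ are stably isomorphic over $\C$,
which is the case if $G_c$ and $G_{c'}$ are stably conjugate.
Then $k_0(c)$ and $k_0(c')$ have the same algebraic closure in $\C$.
\end{theorem}

\begin{corollary}
\label{corollary:families}
Let $G\subset\Cr_2(\C)$ be a finite subgroup whose order is divisible by a prime $p$.
For every $m$, there is an $m$-parameter family of subgroups of $\Cr_{p+1}(\C)$ isomorphic to $G$
in which each stable conjugacy class occurs at most countably many times.
In particular, if $|G|$ is even, then $\Cr_3(\C)$ contains continuum many stable conjugacy classes of subgroups isomorphic to $G$.
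\end{corollary}

\begin{proof}
The set $\mathcal{U}$ is open and dense in $\C^m$, while the algebraic closure of $k_0(c')$ is countable.
\end{proof}

\begin{corollary}
\label{corollary:simple}
For a finite simple non-abelian group $G$, the following are equivalent:
\begin{itemize}
\item[(i)] $\Cr_3(\C)$ contains infinitely many conjugacy classes of subgroups isomorphic to $G$;
\item[(ii)] $\Cr_3(\C)$ contains continuum many stable conjugacy classes of such subgroups;
\item[(iii)] $G$ is one of the groups $\A_5$, $\mathrm{PSL}_2(\mathbb{F}_7)$ and $\A_6$.
\end{itemize}
\end{corollary}

\begin{proof}
The groups in (iii) have even order and act faithfully on $\P^2$, so that (iii) implies (ii) by Corollary~\ref{corollary:families}.
Clearly, (ii) implies (i). Finally, (i) implies (iii) by the results of \cite{Prokhorov} recalled in Section~\ref{section:intro}.
\end{proof}

The proof of Theorem~\ref{theorem:main} rests on the behavior of \eqref{equation:alpha} when one parameter tends to zero.
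Note that the next lemma imposes no condition on the remaining parameters.

\begin{lemma}
\label{lemma:collision}
Let $\kappa\supset k_0$ be algebraically closed, and let $c_1,\ldots,c_m\in\kappa((\eps))$.
Suppose that $c_i\in\eps\kappa[[\eps]]$ for some $i$.
Let $\widehat{F}$ be the completion of $F_\kappa$ along $\Delta(g_i)$, and put $\Omega=\widehat{F}((\eps))$.
Then the class $\alpha_c$ given by \eqref{equation:alpha} vanishes in $\Br(\Omega)$, while $\beta(g_i)$ does not.
\end{lemma}

\begin{proof}
The second assertion follows from Lemma~\ref{lemma:ramified}, because $\Br(\widehat{F})\to\Br(\Omega)$ is injective.

Let us compute $\beta(g_j+c_jh_j)$ over $F_\kappa((\eps))$.
Corestriction commutes with base change, and every element of $1+\eps E_\kappa[[\eps]]$ is a $p$-th power.
If $c_j$ has a pole, then $b(g_j+c_jh_j)\equiv 1$ modulo $\eps$, so that our class is zero.
Otherwise, it equals $\beta(g_j+\bar{c}_jh_j)$, where $\bar{c}_j\in\kappa$ is the constant term of $c_j$.
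In particular, the summand of \eqref{equation:alpha} with $j=i$ vanishes.

It remains to show that $\beta(g_j+\lambda h_j)$ is split by $\widehat{F}$ for all $j\ne i$ and $\lambda\in\kappa$.
By (C), the section $g_j+\lambda h_j$ vanishes in at most one point of $\pi^{-1}(Z(g_i))$.
Hence $Z(g_i)\not\subset Z(g_j+\lambda h_j)$ by (A). Using \eqref{equation:trace}, we get
$$
\Delta(g_i)\not\subset\Delta(g_j+\lambda h_j).
$$
Now apply Lemma~\ref{lemma:local} and \eqref{equation:sum} at the generic point of $\Delta(g_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $k\subset\C$ be the algebraic closure of $k_0(c')$.
By symmetry, it is enough to show that $c\in k^m$. Suppose that $c_i\notin k$ for some $i$.

The class $\alpha_{c'}$ comes from $\Br(F_k)$. Applying de Jong's theorem over $k$, we see that $P_{c'}$ is defined over $F_k$.
Thus there are a smooth projective variety $Y$ over $k$ and an isomorphism
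\begin{equation}
\label{equation:stable}
L_c(t_1,\ldots,t_r)\cong\C(Y_\C)
\end{equation}
over $\C$. By Proposition~\ref{proposition:unramified}, it takes $\beta(g_i)$ to a $p$-torsion class in $\Br(Y_\C)$.
By the Kummer sequence, this class comes from
$$
H^2_{\text{\rm \'et}}(Y_\C,\mu_p)=H^2_{\text{\rm \'et}}(Y,\mu_p).
$$
Hence it is the pull-back of a class $\gamma\in\Br(Y)$.

All these data involve only finitely many elements of $\C$.
So there are a subfield $k_1\subset\C$, finitely generated over $k$ and containing $c_1,\ldots,c_m$,
and a Severi--Brauer variety $P$ over $F_{k_1}$ of class $\alpha_c$, such that \eqref{equation:stable} descends to an isomorphism
$$
F_{k_1}(P)(t_1,\ldots,t_r)\cong k_1(Y_{k_1})
$$
that takes $\beta(g_i)$ to the pull-back of $\gamma$.

By Remark~\ref{remark:constants}, we can embed $k_1$ over $k$ into $\kappa((\eps))$ so that $c_i\in\eps\kappa[[\eps]]$.
In the notation of Lemma~\ref{lemma:collision}, this gives embeddings
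$$
F_{k_1}\hookrightarrow F_\kappa((\eps))\hookrightarrow\Omega.
$$
By that lemma, $\alpha_c$ is split by $\Omega$. Thus $P$ has an $\Omega$-point,
and the embedding extends to $F_{k_1}(P)$ by Remark~\ref{remark:embedding}.

One has $\widehat{F}\cong\Lambda((u))$ over $\kappa$, where $\Lambda$ is the function field of the curve $\Delta(g_i)$ over $\kappa$.
Since $\Br(\Lambda)=0$, the field $\Omega$ is of the form \eqref{equation:Omega} with $\Bbbk=k$.
Therefore, $\beta(g_i)$ vanishes in $\Br(\Omega)$ by Lemma~\ref{lemma:test}.
This contradicts Lemma~\ref{lemma:collision}.
\end{proof}

Theorem~\ref{theorem:main} determines the parameter $c$ only up to a countable set, and we do not know whether this set can be made finite.
For groups of odd order, the construction of Section~\ref{section:surfaces} gives nothing in rank three.

\begin{thebibliography}{99}

\bibitem{AM}
M.~Artin, D.~Mumford, \emph{Some elementary examples of unirational varieties which are not rational},
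Proc. London Math. Soc. \textbf{25} (1972), 75--95.

\bibitem{BP}
F.~Bogomolov, Yu.~Prokhorov, \emph{On stable conjugacy of finite subgroups of the plane Cremona group, I},
Cent. Eur. J. Math. \textbf{11} (2013), 2099--2105.

\bibitem{CS12}
I.~Cheltsov, C.~Shramov, \emph{Three embeddings of the Klein simple group into the Cremona group of rank three},
Transform. Groups \textbf{17} (2012), 303--350.

\bibitem{CS14}
I.~Cheltsov, C.~Shramov, \emph{Five embeddings of one simple group},
Trans. Amer. Math. Soc. \textbf{366} (2014), 1289--1331.

\bibitem{CTO}
J.-L.~Colliot-Th\'el\`ene, M.~Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford},
Invent. Math. \textbf{97} (1989), 141--158.

\bibitem{CTS}
J.-L.~Colliot-Th\'el\`ene, A.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{DI}
I.~Dolgachev, V.~Iskovskikh, \emph{Finite subgroups of the plane Cremona group},
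Progr. Math. \textbf{269} (2009), 443--548.

\bibitem{FKS}
B.~Fein, W.~Kantor, M.~Schacher, \emph{Relative Brauer groups II},
J. Reine Angew. Math. \textbf{328} (1981), 39--57.

\bibitem{GS}
P.~Gille, T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem{deJong}
A.\,J.~de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface},
Duke Math. J. \textbf{123} (2004), 71--94.

\bibitem{Krylov}
I.~Krylov, \emph{Families of embeddings of the alternating group of rank $5$ into the Cremona group}, arXiv:2005.07354.

\bibitem{Popov}
V.~Popov, \emph{Some subgroups of the Cremona groups}, in: Affine algebraic geometry, World Scientific, 2013, 213--242.

\bibitem{Prokhorov}
Yu.~Prokhorov, \emph{Simple finite subgroups of the Cremona group of rank $3$},
J. Algebraic Geom. \textbf{21} (2012), 563--600.

\bibitem{Schreieder}
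S.~Schreieder, \emph{Variation of stable birational types in positive characteristic},
\'Epijournal G\'eom. Alg\'ebrique \textbf{3} (2019).

\bibitem{Shinder}
E.~Shinder, \emph{Variation of stable birational types of hypersurfaces}, with an appendix by C.~Voisin, preprint, 2019.

\bibitem{Voisin}
C.~Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle},
Invent. Math. \textbf{201} (2015), 207--237.

\end{thebibliography}

\end{document}
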